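# Boone–Higman embeddings for Kazhdan groups, semigroups, associative algebras and Lie algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every finitely generated group with solvable word problem embeds quasi-isometrically in a finitely presented simple group with Kazhdan's property (T). We also prove the analogues of the Boone–Higman conjecture for semigroups, associative algebras and Lie algebras. All four results come from one construction of finitely presented simple rings. Its starting point is a 2-transitive action of a finitely presented group whose point stabilizer encodes an arbitrary recursive presentation.

## 1. Introduction

Boone and Higman [BH] proved that a finitely generated group has solvable word problem if and only if it embeds in a simple subgroup of a finitely presented group. They conjectured that the simple group itself can be taken finitely presented. The same question arises for semigroups and algebras.

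Throughout, $k$ is a field finitely generated over its prime field. Associative algebras are unital and nonzero. An associative or Lie algebra is *central simple* if it is simple after every extension of scalars; equivalently, it is simple with centroid $k$. A finitely generated algebra has *decidable linear dependence* if an algorithm decides whether given expressions in the generators are linearly dependent. For finite $k$, this is equivalent to solvability of the word problem.

**Theorem A.**

1. A finitely generated group has solvable word problem if and only if it embeds in a finitely presented simple group with property (T). The embedding can be chosen quasi-isometric.
2. A finitely generated semigroup has solvable word problem if and only if it embeds in a finitely presented congruence-free monoid.
3. A finitely generated associative $k$-algebra has decidable linear dependence if and only if it embeds in a finitely presented central simple associative $k$-algebra.
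4. A finitely generated Lie $k$-algebra has decidable linear dependence if and only if it embeds in a finitely presented central simple Lie $k$-algebra.

One ring supplies all four kinds of target.

**Theorem B.** Every finitely generated associative $k$-algebra with decidable linear dependence embeds unitally in a finitely presented central simple algebra $R$ such that:

1. the Lie algebra $R/k$ is finitely presented and central simple;
2. if $k=\mathbb F_2$, the unit group $R^\times$ is finitely presented, simple, and has property (T);
3. if $k=\mathbb F_2$, the multiplicative monoid of $R$ is finitely presented and congruence-free.

The ring is built from a permutation group. Call an epimorphism *finitely related* if its kernel is the normal closure of a finite set. Such epimorphisms are closed under composition.

**Theorem C.** Let $G$ be a finitely presented group with solvable word problem, and let $K$ be a finitely generated recursively presented group. There is a finitely presented group $\Gamma$, acting faithfully and transitively on a countable set with finitely many orbits on pairs, such that:

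1. $G$ is a retract of $\Gamma$;
2. a point stabilizer is finitely generated and has a finitely related epimorphism onto $K$.

### Previous results and what is new

For groups, the conjecture was proved for $\mathrm{GL}_n(\mathbb Z)$ by Scott, for hyperbolic groups in [BBMZ1], for countable abelian groups by Belk, Hyde and Matucci [BHM], and for $\mathrm{Aut}(F_n)$ in [BFHZ]. See [BBMZ2, FWZ] for further cases. Zaremsky [Z] showed that a group with an action as in Theorem C embeds in a finitely presented simple twisted Brin–Thompson group. Thus Sections 3 and 4 already prove the conjecture in its permutational form [FWZ, Conjecture 1.5].

Without simplicity, Bartholdi and Mikhailov [BM] embed every finitely presented group in a group of type $F_n$, and they report OpenAI's improvement to type $F_\infty$. I also recall companion announcements by OpenAI of the Boone–Higman conjecture for groups, using algebras and Steinberg groups, and of a version with simple targets of type $F_\infty$. I have not been able to consult or confirm these. I therefore claim no priority for the bare conjecture for groups, for its permutational form, or for the idea of approaching it through algebras. Nothing below depends on those announcements, and I do not prove type $F_\infty$.

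To my knowledge, all four parts of Theorem A are new. The closest results I know are these.

- Infinite finitely presented simple Kazhdan groups exist by Caprace and Rémy [CR]. Chatterji and Kassabov [CK] use elementary matrices to embed groups in Kazhdan groups, and remark that a finitely presented simple Kazhdan target seems unlikely in general.
- Maltcev [M] proved part 2 for finite semigroups.
- Weaker Boone–Higman theorems, in which the simple object need not be finitely presented, appear in [BH] for semigroups and in [EMN] for other algebraic systems. Belyaev [Be] proved Higman's embedding theorem for associative algebras.

## 2. Tools

Besides textbook facts, we use the following published results.

- **(F1)** Brin's group $3V$ and Houghton's group on three rays are finitely presented [HM, Br2]. Both are defined below.
- **(F2)** Suppose a group acts on a simply connected simplicial complex with one orbit of vertices, finitely many orbits of edges and triangles, and finitely generated edge stabilizers. Then it is obtained from a vertex stabilizer by adding finitely many generators and relations [Br1].
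- **(F3)** For a finitely generated unital ring $R$ and $n\ge3$, the elementary group $E_n(R)$ is finitely generated and has property (T) [EJ].
- **(F4)** For a finitely presented unital ring $R$ and $n\ge4$, the Steinberg group $\mathrm{St}_n(R)$ is finitely presented [KM].
- **(F5)** For an associative $k$-algebra $R$ and $n\ge5$, the kernel of the surjection $\mathfrak{st}_n(R)\to\mathfrak{sl}_n(R)$ is the cyclic homology group $HC_1(R)$ [KL].
- **(F6)** A finitely generated group with solvable word problem embeds quasi-isometrically in a finitely presented group with a recursive isoperimetric function, and hence with solvable word problem [BORS].

The next lemma is a twisted form of the usual presentation of a wreath product [C].

**Lemma 2.1.** Let $\Gamma$ act transitively on $X$, and let $L$ be the stabilizer of $x_0$. Let $M$ be a direct sum of groups $\bigoplus_{x\in X}T_x$, or a tensor product of algebras $\bigotimes_{x\in X}T_x$. Suppose $\Gamma$ acts on $M$ with $g(T_x)=T_{gx}$, and put $T=T_{x_0}$. Then $M\rtimes\Gamma$ is obtained from the free product of $T$ with $\Gamma$ (respectively $k[\Gamma]$) by imposing
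$$ltl^{-1}=l(t),\qquad t\text{ commutes with }gt'g^{-1}.\tag{2.1}$$
Here $l$ ranges over generators of $L$, the elements $t,t'$ over generators of $T$, and $g$ over representatives of the double cosets $LgL\ne L$.

*Proof.* The relations hold in $M\rtimes\Gamma$. In the presented object, the first family makes the map $g(t)\mapsto gtg^{-1}$ well defined on $T_{gx_0}$, independently of the choice of $g$. The second family makes the images of distinct factors commute. These maps assemble to a $\Gamma$-equivariant homomorphism from $M$, which gives the inverse of the natural map. ∎

Given a homomorphism $\psi$ defined on $L$, choose elements $g_x$ with $g_xx_0=x$ and $g_{x_0}=1$. The *induced cocycle* is $\alpha(g,x)=\psi(g_{gx}^{-1}gg_x)$. It satisfies
$$\alpha(gh,x)=\alpha(g,hx)\,\alpha(h,x),\qquad \alpha(l,x_0)=\psi(l)\quad(l\in L).$$

## 3. Programming a point stabilizer

**Proposition 3.1.** There is an infinite finitely generated group $E^*$ with solvable word problem that has the following property. For every finitely generated recursively presented group $K$, some finitely presented subgroup $E\le E^*$ acts 2-transitively on a countably infinite set $X$, with a finitely generated point stabilizer that has a finitely related epimorphism onto $K$.

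The action need not be faithful. The proof simulates a machine in a Brin–Thompson group, as Belk and Bleak did [BB], and then forms a double, as in Higman's rope trick.

*Proof.* **Step 1: the group $Q=3V$.** Let $\mathfrak C=\{0,1\}^{\mathbb N}$. A *brick* is a set $u_1\mathfrak C\times u_2\mathfrak C\times u_3\mathfrak C$, where the $u_i$ are finite words. A *prefix map* between bricks is a map $(u_i\omega_i)_i\mapsto(u_i'\omega_i)_i$. The group $Q$ consists of the bijections of $\mathfrak C^3$ that are finite unions of prefix maps. It is finitely presented by (F1). Composing prefix maps solves its word problem.

Let $X$ be the set of triples of eventually zero sequences, and let $o\in X$ be the zero triple. Any two nonempty clopen sets can be cut into the same number of bricks, so they are related by a bijection made of prefix maps. Two distinct points of $X$ are the images of $o$ under prefix maps from $\mathfrak C^3$ onto small disjoint bricks. Hence $Q$ is 2-transitive on $X$. Moreover, for nonempty clopen $W$, the subgroup $Q[W]$ of elements supported in $W$ is isomorphic to $Q$ and transitive on $X\cap W$.

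The stabilizer $Q_o$ is finitely generated, by the argument of [BHM, Appendix A]. Put $W_0=(0\mathfrak C)^3$. Choose $t_i\in Q$ that on $W_0$ prepends $0$ to coordinate $i$, and put $t=t_1t_2t_3$. Every element of $Q_o$ agrees near $o$ with some $t_1^{n_1}t_2^{n_2}t_3^{n_3}$. The sets $t^nW_0$ form a neighbourhood basis at $o$, so an element that is trivial near $o$ lies in some $t^nQ[\mathfrak C^3\setminus W_0]t^{-n}$. Thus the $t_i$ and $Q[\mathfrak C^3\setminus W_0]$ generate $Q_o$.

**Step 2: a free action.** Write $K=F/N$, with $F$ free of finite positive rank. Let $\Sigma$ consist of the free generators and their inverses. Put $\mathcal D=0\mathfrak C\times\mathfrak C^2$. We construct a homomorphism $F\to Q$ such that
$$X=\bigsqcup_{f\in F}f(X\cap\mathcal D).\tag{3.1}$$

Partition $\mathfrak C$ into cones $p_b\mathfrak C$, indexed by $b\in\Sigma\cup\{0\}$, with $p_0=0$. For each $a\in\Sigma$, partition $\mathfrak C$ into cones $q_{ab}\mathfrak C$, indexed by $b\in(\Sigma\cup\{0\})\setminus\{a^{-1}\}$, with $q_{a0}=0$. Define a bijection
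$$h_a\colon\mathfrak C\setminus p_{a^{-1}}\mathfrak C\to p_a\mathfrak C,\qquad p_b\omega\mapsto p_aq_{ab}\omega.$$
Let $a$ act on the first coordinate by $h_a$ off $p_{a^{-1}}\mathfrak C$, and by $h_{a^{-1}}^{-1}$ on $p_{a^{-1}}\mathfrak C$. Then $a$ and $a^{-1}$ act by inverse maps.

A nonempty reduced word $a_1\cdots a_n$ sends $0\omega$ to
$$p_{a_1}q_{a_1a_2}\cdots q_{a_{n-1}a_n}0\omega.$$
Every $q_{ab}$ with $b\ne0$ begins with $1$. So each eventually zero sequence beginning with $1$ has exactly one expression of this form. This proves (3.1).

**Step 3: a machine that always stops.** Let $r_0,r_1,\dots$ be a computable list of words over $\Sigma$ that normally generate $N$. Consider deterministic machines with two stacks, over a finite alphabet containing $\Sigma$, a blank $0$ and a tally $\bullet$. A step is determined by the state and the two top letters, and replaces those letters by words.

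Choose such a machine, with distinct states *start* and *print*, that behaves as follows. From state *start*, with any eventually blank stacks of which the first has exactly $i$ leading tallies, it halts in state *print* with $r_i0$ at the top of the first stack. Such a machine exists: two stacks simulate a Turing tape, and by first placing markers the machine can ignore the remaining stack contents. We may assume that a step is defined exactly when the state is not *print*, and that every step changes the state.

Add a third stack, the *fuel*, and a new state *rest*. For a configuration $x$ not in state *rest*, define a successor $\tau x$ and a label $\ell(x)\in F$.

- Suppose the state is not *print*. If the top fuel letter is $\bullet$, remove it and perform one machine step. Otherwise pass to *rest*. In both cases the label is $1$.
- Suppose the state is *print*. If the top letter $a$ of the first stack lies in $\Sigma$, remove it; the label is $a$. Otherwise pass to *rest*, with label $1$.

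Encode the letters by a complete binary prefix code in which the blank is coded by $0$. Encode the states by another complete prefix code. Prepend $0$ and the code of the state to the code of the first stack. This identifies the set of configurations with $\mathcal D$, and the set of eventually blank ones with $X\cap\mathcal D$. The map $\tau$ is a finite union of prefix maps $\tau_j\colon U_j\to U_j'$, each with a constant label $\ell_j$.

Every $x\in X\cap\mathcal D$ reaches *rest*, because it has finitely much fuel and printing removes nonblank letters. Let
$$\lambda(x)=\ell(x)\,\ell(\tau x)\,\ell(\tau^2x)\cdots\in F$$
be the product of the labels on the way. Let $W\subseteq\mathcal D$ be the clopen set of configurations in state *start* or *rest*. On $X\cap W$, the values of $\lambda$ are exactly $1$ and the $r_i$.

**Step 4: a transitive subgroup.** The sets $U_j$ and $\ell_jU_j'$ are disjoint. Indeed, either $\ell_j=1$ and the state changes, or $\ell_j\in\Sigma$ and $\ell_j\mathcal D\cap\mathcal D=\emptyset$. Let $y_j\in Q$ be the involution that exchanges these sets by $\ell_j\tau_j$ and fixes all other points.

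Let $Y$ consist of the $y_j$ and a finite generating set of $Q[W]$. Put $\Phi=F*F(Y)$, where $F(Y)$ is free on $Y$. Let $\rho\colon\Phi\to Q$ be the resulting homomorphism, and let $\pi\colon\Phi\to F$ kill $Y$.

For $x\in U_j$ we have $\tau x=\ell_j^{-1}y_jx$. By (3.1) and Step 3, every $\Phi$-orbit in $X$ meets $W$. Hence $\Phi$ is transitive on $X$. Fix $x_0\in X\cap W$. We claim that
$$\text{the normal closure of }\pi(\Phi_{x_0})\text{ in }F\text{ is }N.\tag{3.2}$$

Using (3.1), define $v\colon X\to F/N$ by $v(fx)=f\lambda(x)N$ for $f\in F$ and $x\in X\cap\mathcal D$. This map is $F$-equivariant. It is invariant under $y_j$, since $\lambda(x)=\ell(x)\lambda(\tau x)$. It is invariant under $Q[W]$, since it is trivial on $X\cap W$. Thus $v(gx)=\pi(g)v(x)$ for all $g\in\Phi$ and $x\in X$, and so $\pi(\Phi_{x_0})\subseteq N$.

Conversely, choose $x\in X\cap W$ with $\lambda(x)=r_i$. Move $x_0$ to $x$ using $Q[W]$, follow the trajectory of $x$ using the elements $\ell_j^{-1}y_j$, and return to $x_0$ using $Q[W]$. This gives an element of $\Phi_{x_0}$ whose image under $\pi$ is $r_i^{-1}$. Hence (3.2) holds.

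**Step 5: the double.** Put
$$P=Q\times\Phi,\qquad D=\{(\rho(g),g):g\in\Phi\},\qquad E=P*_DP',$$
where $P'$ is a copy of $P$. The group $E$ is finitely presented. It acts 2-transitively on $X$ through the projections of $P$ and $P'$ to $Q$. Let $L=E_{x_0}$.

Since $D$ is transitive on $X$, we have $E=LD$. So $L$ is transitive on the edges of the Bass–Serre tree, and
$$L=P_{x_0}*_{D_{x_0}}P'_{x_0},\qquad P_{x_0}=Q_{x_0}\times\Phi.$$
In particular $L$ is finitely generated. Kill the finitely generated subgroup $P'_{x_0}$, and kill $Q_{x_0}$ and $Y$ in the first factor. The quotient is $\Phi/\langle\!\langle Y,\Phi_{x_0}\rangle\!\rangle$, which is $K$ by (3.2).

Finally, $P=Q\rtimes D$. Hence $E=(Q*Q)\rtimes\Phi$, where $g\in\Phi$ acts on each free factor as conjugation by $\rho(g)$. Using $\rho$ and an embedding $\Phi\to F_2$, we embed $E$ in
$$E^*=\big((Q*Q)\rtimes Q\big)\times F_2,$$
where $Q$ acts on each free factor by conjugation. This group does not depend on $K$. It is finitely generated, and normal forms in the free product solve its word problem. ∎

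## 4. Proof of Theorem C

Let $Z=\mathbb N\times\{1,2,3\}$, a union of three rays. Houghton's group $J$ consists of the permutations of $Z$ that are eventually translations on each ray. It contains all finitary permutations, and its point stabilizers are isomorphic to $J$.

**Construction.** Put $H=E^*\times G$ and $\Omega=H\sqcup\{\infty\}$. Let $H$ act by left translation, fixing $\infty$, and put
$$S=\mathrm{FSym}(\Omega)\rtimes H\le\mathrm{Sym}(\Omega).$$
This group is 2-transitive, and is generated by $H$ and the transposition $(1\ \infty)$. It has solvable word problem because $H$ does. The stabilizer $S_\infty$ is generated by $H$ and the transpositions $(1\ h)$, for $h\neq1$ in a finite generating set of $H$.

Apply Proposition 3.1 to $S\times K$, obtaining $E_0\le E^*$ acting on $X$. Put $E=E_0\times G\le S$, with $G$ acting trivially on $X$. Then $E$ is finitely presented. The stabilizer $L=E_{x_0}$ is finitely generated and has finitely related epimorphisms $\psi\colon L\to S$ and $L\to K$. Let $\alpha$ be the cocycle induced by $\psi$.

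Let $T=S\wr_ZJ$ be the restricted wreath product, acting on $Z\times\Omega$. For $s,s'\in S$, let $\delta(s,s')\in S^Z$ take the values $s$, $s'$, $1$ on the first, second and third ray respectively. This element normalizes $T$, because each element of $J$ moves only finitely many points between rays.

Let $E$ act on $\Xi=X\times(Z\times\Omega)$ by
$$g(x,\zeta)=\big(gx,\ \delta(\alpha(g,x),g)\,\zeta\big).$$
This action normalizes $M=\bigoplus_{x\in X}T_x$, where $T_x$ is a copy of $T$ acting on the fibre over $x$. Put $\Gamma=M\rtimes E$. It retracts onto $G$.

**The action on $\Xi$.** Suppose $mg$ acts trivially, with $m\in M$ and $g\in E$. Choose $x$ so that $m$ is trivial in the fibre over $gx$. Looking at the second ray shows that $g$ acts trivially on $\Omega$. Hence $g=1$, and then $m=1$. So the action is faithful.

The group $T$ is transitive on $Z\times\Omega$ and has three orbits on pairs. Since $E$ is 2-transitive on $X$, the group $\Gamma$ is transitive on $\Xi$ and has four orbits on pairs.

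Choose $z$ on the third ray. The point $\xi=(x_0,z,\infty)$ is fixed by $L$, and $\Gamma_\xi=M_\xi\rtimes L$, where
$$M_\xi=T_{(z,\infty)}\times\bigoplus_{x\ne x_0}T_x,\qquad T_{(z,\infty)}=\Big(S_\infty\times\bigoplus_{z'\ne z}S\Big)\rtimes J_z.$$
The groups $T$ and $T_{(z,\infty)}$ are finitely generated, and $L$ is transitive on $X\setminus\{x_0\}$. So $M_\xi$ is generated by the $L$-conjugates of a finite set. Therefore $\Gamma_\xi$ is finitely generated, and $\Gamma_\xi\to L\to K$ is finitely related.

**Finite presentation.** Choose an epimorphism $F_m\to L$, written $w\mapsto\bar w$, from a free group of finite rank. Map $F_m$ onto $S$ by $w\mapsto\psi(\bar w)$. The kernel of this map is normally generated by the words with $\bar w=1$, together with a finite set $\mathcal K$.

The group $\tilde T=F_m\wr_ZJ$ maps onto $T$, and it is finitely presented by Lemma 2.1. Choose an endomorphism $\eta$ of $F_m$ with $\psi(\overline{\eta(w)})=\bar w$ in $S$. Conjugation by $\delta(w,\eta(w))\in F_m^Z$ defines a homomorphism $\theta\colon F_m\to\mathrm{Aut}(\tilde T)$. It lifts the action of $L$ on $T=T_{x_0}$.

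Fix $g\in E\setminus L$ and put $z_0=(0,1)$. Let $\tilde\Gamma$ be the quotient of $E*\tilde T$ by
$$\bar w\,t\,\bar w^{-1}=\theta(w)(t),\qquad[t,gt'g^{-1}]=1,\qquad\kappa_{z_0}=1.$$
Here $w$ ranges over a basis of $F_m$, and $t,t'$ over a finite generating set of $\tilde T$. The element $\kappa_{z_0}$ is the copy of $\kappa\in\mathcal K$ at $z_0$. The group $\tilde\Gamma$ is finitely presented and maps onto $\Gamma$. The first relation extends to all $w\in F_m$ and $t\in\tilde T$.

Let $j\in J$ fix the second ray and translate the line formed by the other two, with $j(0,3)=z_0$. In $\tilde T$ we have
$$\theta(w)(j)\,j^{-1}=w_{z_0}.$$
If $\bar w=1$, the left side is trivial in $\tilde\Gamma$, and hence so is $w_{z_0}$. Thus $\tilde T\to\tilde\Gamma$ factors through $T$. Lemma 2.1 now gives $\tilde\Gamma\cong\Gamma$. ∎

## 5. Finitely presented simple algebras

We first embed in a recursively presented simple algebra. The construction is an algebraic analogue of Kumjian's Cuntz–Pimsner algebras [Ku].

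**Lemma 5.1.** A finitely generated associative algebra $A$ with decidable linear dependence embeds unitally in an infinite-dimensional central simple algebra $A'$ that is finitely generated and recursively presented.

*Proof.* Select a basis $e_0,e_1,\dots$ of $A$ greedily from the monomials. Coordinates in this basis are computable. Put $V=A[t]$. Define a computable linear map $\epsilon\colon V\to k$ by
$$\epsilon(e_it^n)=\begin{cases}1&\text{if }n=2^q\text{ with }q\text{ an odd multiple of }2^i,\\0&\text{otherwise.}\end{cases}$$
Let $v\in V$ have degree $d$, and let $j\le d$. For $n>2d$ of the displayed form, $\epsilon(vt^{n-j})$ is the coefficient of $e_it^j$ in $v$. Since $t$ is central, every linear functional on a finite-dimensional subspace of $V$ has the form $\epsilon(\,\cdot\,u)$, and also the form $\epsilon(u\,\cdot\,)$.

Put
$$A'=\langle V,s,s^*\mid s^*vs=\epsilon(v)\ \ (v\in V)\rangle.$$
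This algebra is finitely generated and recursively presented. It acts on $\bigoplus_{m\ge1}V^{\otimes m}$ as follows. The algebra $V$ multiplies the first factor, $s\zeta=1\otimes\zeta$, $s^*(v\otimes\zeta)=\epsilon(v)\zeta$, and $s^*$ kills $V^{\otimes1}$. Hence $V$ embeds in $A'$.

The algebra $A'$ is spanned by the products
$$(v_1s)\cdots(v_ms)\,v\,(s^*v_1')\cdots(s^*v_n').$$
Represent a nonzero $c\in A'$ by a tensor in $\bigoplus_{m,n}V_0^{\otimes m}\otimes V_0\otimes V_0^{\otimes n}$, where $V_0\subset V$ is finite-dimensional. Let $n$ be least such that some $(m,n)$-component is nonzero. Choose $u_1,\dots,u_n$ so that contracting the last $n$ factors with the functionals $\epsilon(\,\cdot\,u_i)$ leaves this component nonzero. Choose a nonzero $w\in k[t]$ with $\epsilon(V_0w)=0$, and put
$$c'=c\,(u_ns)\cdots(u_1s)(ws).$$
The components with more than $n$ factors $s^*$ are killed. Multiplication by $w$ is injective on $V$. So $c'$ is represented by a nonzero tensor in $\bigoplus_{m\ge1}V^{\otimes m}$, where $v_1\otimes\cdots\otimes v_m$ stands for $(v_1s)\cdots(v_ms)$.

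Let $m$ be the least degree occurring in this tensor. Choose $u_1',\dots,u_m'$ so that the functionals $\epsilon(u_i'\,\cdot\,)$ contract that component to $1$. Choose $w'\ne0$ so that $\epsilon(w'\,\cdot\,)$ kills all tensor factors occurring in $c'$. Then
$$(s^*w')(s^*u_m')\cdots(s^*u_1')\,c'=s^*w'.$$
For suitable $u$ we have $s^*w'us=1$. Thus $A'$ is simple. The same argument applies after any extension of scalars. ∎

**Lemma 5.2.** Let $T$ be an infinite-dimensional central simple associative algebra. Let $\Gamma$ act on $\Theta=\bigotimes_{\xi\in\Xi}T_\xi$, where $T_\xi\cong T$, permuting the factors by a faithful action on $\Xi$. Then $\Theta\rtimes\Gamma$ is central simple.

*Proof.* The algebra $\Theta$ is a directed union of finite tensor products of central simple algebras, so it is simple. In a nonzero ideal of $\Theta\rtimes\Gamma$, choose a nonzero element $\sum u_gg$ with smallest support. We may arrange that $u_1=1$. Its commutator with any $x\in\Theta$ has smaller support, so $xu_g=u_g\,g(x)$ for all $g$.

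Suppose $g\ne1$ and $u_g\ne0$. Choose $\xi$ with $g\xi\ne\xi$. Write $u_g=\sum b_i\otimes c_i$, with $b_i\in T_\xi$ and with linearly independent $c_i$ in the product of the other factors. For $x\in T_\xi$ we get
$$\sum xb_i\otimes c_i=\sum b_i\otimes c_i\,g(x).$$
So the $b_i$ span a nonzero finite-dimensional left ideal of $T$. This is impossible, since a simple algebra acts faithfully on each nonzero left ideal. Hence the ideal contains $1$. The hypotheses persist under extension of scalars. ∎

**Proposition 5.3.** A finitely generated associative algebra with decidable linear dependence embeds unitally in a finitely presented central simple algebra.

*Proof.* Take $A'=k\langle Y\rangle/I$ from Lemma 5.1, with $Y$ finite. Choose a finitely generated subring $k_0$ with fraction field $k$. The ideal $I$ is spanned by $I_0=I\cap k_0\langle Y\rangle$. Put
$$\tilde T=M_3(k\langle Y\rangle),\qquad T=M_3(A'),\qquad\tilde K=E_3(k_0\langle Y\rangle).$$
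The algebra $\tilde T$ is finitely presented, and the group $\tilde K$ is finitely generated. The image $K$ of $\tilde K$ in $T^\times$ is recursively presented, because $I$ is recursively enumerable.

Theorem C, with $G=1$, gives an action of $\Gamma$ on $\Xi$, a point stabilizer $L$, and a finitely related epimorphism $\psi\colon L\to K$. Let $\alpha$ be the induced cocycle. Let $g\in\Gamma$ act on $T^{\otimes\Xi}$ by sending $t$ in factor $\xi$ to $\alpha(g,\xi)\,t\,\alpha(g,\xi)^{-1}$ in factor $g\xi$. Then $A''=T^{\otimes\Xi}\rtimes\Gamma$ contains $A'$, and it is central simple by Lemma 5.2.

Choose generators $l_1,\dots,l_m$ of $L$ and lifts $\tilde l_i\in\tilde K$ of the $\psi(l_i)$. Enlarge the list so that the $\tilde l_i$ generate $\tilde K$. Form the free product of $\tilde T$ and $k[\Gamma]$. Impose the finitely many relations (2.1), with $l_i$ acting as conjugation by $\tilde l_i$. Also impose $\kappa(\tilde l)=1$ for finitely many words $\kappa$ whose values $\kappa(l)$ normally generate $\ker\psi$. The result is a finitely presented algebra that maps onto $A''$.

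In this algebra, $L$ acts by conjugation on the image of $\tilde T$, and $w(l)$ acts as conjugation by $w(\tilde l)$ for every word $w$. The elements $\kappa(l)$ act trivially, so all of $\ker\psi$ does.

Given $r\in I_0$, choose $w$ with $w(\tilde l)=1+rE_{12}$. Then $w(l)\in\ker\psi$. So the image of $1+rE_{12}$ commutes with the image of $E_{22}$, which says that the image of $rE_{12}$ is zero. Thus the map from $\tilde T$ factors through $T$. By Lemma 2.1, our finitely presented algebra is $A''$. ∎

## 6. A finitely presented simple infinite sum ring

To pass from rings to groups and Lie algebras we must control central extensions. We do so by tensoring with a fixed algebra that carries an Eilenberg swindle.

**Proposition 6.1.** There is a finitely presented $k$-algebra $C$ with the following property. For every central simple associative algebra $A$, the algebra $R=C\otimes A$ is central simple and satisfies:

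- **(R1)** For every $r\ne0$ there are $x,y\in R$ with $xry=1$.
- **(R2)** There are $a,a^*,b,b^*\in R$ and a unital algebra endomorphism $\phi$ of $R$ such that
$$a^*a=b^*b=aa^*+bb^*=1,\qquad a^*b=b^*a=0,\qquad\phi(r)=ara^*+b\phi(r)b^*.$$

Condition (R1) is pure infiniteness as in [AGP]. Condition (R2) defines Wagoner's infinite sum rings [W].

*Proof.* **Definition.** Let $\mathcal T=k\langle b,b^*\mid b^*b=1\rangle$ and $p=1-bb^*$. Let $Z$ and $J$ be as in Section 4. The algebra $B=\mathcal T^{\otimes Z}\rtimes J$ is finitely presented by Lemma 2.1. Write $t_z$ for the copy of $t\in\mathcal T$ at $z$. For finite $I\subset Z$, put $p_I=\prod_{z\in I}p_z$.

Put $z_i=(i,1)$, and let $\sigma\in J$ be the transposition $(z_0\ z_1)$. Let $\iota\colon Z\to Z$ send $z_i$ to $z_{i+1}$ and fix the other two rays. Define an endomorphism $\phi$ of $B$ as follows: $\phi(t_z)=t_{\iota z}$, and $\phi(j)$ fixes $z_0$ and equals $\iota j\iota^{-1}$ elsewhere.

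Let $C$ be obtained from $B$ by adjoining $a,a^*$ subject to
$$a^*a=1,\qquad aa^*=p_{z_0},\qquad ax=\phi(x)a\ \ (x\in B),\qquad\sigma p_{z_0}p_{z_1}=p_{z_0}p_{z_1}.$$
The third relation is needed only for generators $x$, so $C$ is finitely presented.

Let $\mathcal W$ be the vector space whose basis is the set of all functions $\xi\colon Z\to\mathbb N$. View such a function as three stacks of numbers. The generators act as follows.

- $J$ permutes the coordinates.
- $b_z$ adds $1$ to $\xi(z)$, and $b_z^*$ subtracts $1$.
- $a$ pushes a $0$ onto the first stack, and $a^*$ pops a $0$ from it.

An impossible operation gives the zero vector. The relations hold, so $C$ acts on $\mathcal W$.

**The action is faithful.** Since $p_{z_0}$ commutes with $\phi(B)$, we have $xa^*=a^*\phi(x)$ for $x\in B$. Also $a^ma^{*m}=p_{z_0}\cdots p_{z_{m-1}}$. Hence $C$ is spanned by the elements $a^{*m}xa^n$. For each $c\in C$, some $a^mc$ therefore lies in $\sum_nBa^n$. As $a$ is left invertible, it suffices to show that this subspace acts faithfully.

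Let $j\in J$, let $n\ge0$, and let $I\subset Z$ be finite. Let $f$ be the restriction of $j\iota^n$ to $Z\setminus I$, and let $O$ be the finite complement of its image. Put
$$v_f=ja^np_I=p_Oja^n.$$
This element depends only on $f$. Indeed, $n=|O|-|I|$, and two choices of $j$ differ on the left by a permutation $\pi$ of $O$. The conjugates of the last defining relation give $\pi p_O=p_O$.

Write $b^{(d)}=b^d$ for $d\ge0$, and $b^{(d)}=b^{*|d|}$ for $d<0$. The algebra $\mathcal T$ is spanned by the $b^{(d)}$ and the $b^mpb^{*l}$. The left ideal $\mathcal Tp$ is spanned by the $b^mp$.

Expand an element of $\mathcal T^{\otimes Z}ja^n$ accordingly, using $ja^n=p_zja^n$ for $z\notin j\iota^nZ$. At the other coordinates, move each factor $pb^{*l}$ to the right through $ja^n$. This shows that $\sum_nBa^n$ is spanned by the elements
$$\prod_{z\in O}b_z^{m_z}\prod_{z\notin O}b_z^{(d_z)}\cdot v_f\cdot\prod_{z\in I}b_z^{*l_z},\tag{6.1}$$
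where almost all $d_z$ vanish.

The element (6.1) kills $\xi$ unless $\xi|_I=l$. In that case it produces the function $\eta$ given by
$$\eta|_O=m,\qquad\eta(fz)=\xi(z)+d_{fz},$$
provided these values are nonnegative.

Consider a nonempty linear combination of elements (6.1), with distinct data $(f,m,d,l)$ and nonzero coefficients. Choose $N$ larger than all the numbers $m_z,|d_z|,l_z$ involved. Choose a term whose set $I$ is minimal under inclusion. Let $\xi$ equal $l$ on $I$, and let it take distinct positive multiples of $2N$ elsewhere.

The terms that do not kill $\xi$ are exactly those with this $I$ and this $l$. For each of them, the output $\eta$ determines $f$, $m$ and $d$. So the outputs are distinct basis vectors, and the combination acts nontrivially. This proves faithfulness.

**Proof of (R2).** Identify $\mathcal W$ with $k^{(\mathbb N)}\otimes\mathcal W$ by splitting off the top entry of the first stack. For $c\in C$, put $\phi(c)=1\otimes c$. This extends $\phi$ on $B$, and $\phi(a)=\sigma a$ and $\phi(a^*)=a^*\sigma$. By faithfulness, $\phi$ is an endomorphism of $C$.

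Take $b=b_{z_0}$ and $b^*=b_{z_0}^*$. The identities in (R2) follow by separating the cases $\xi(z_0)=0$ and $\xi(z_0)>0$. On $R$ we use $\phi\otimes\mathrm{id}_A$.

**Proof of (R1).** Let $w$ be a triple of finite sequences of natural numbers. Let $s_w$ push $w$ onto the three stacks, and let $s_w^*$ pop it. These operators lie in $C$, since pushing a $0$ onto any stack has the form $ja$.

If $c$ is a generator of $C$ and the components of $w$ are long enough, then $cs_w$ is zero or is some $s_v$. The lengths in $v$ differ boundedly from those in $w$. So for $r\in R$ there is an $n$ such that, whenever all components of $w$ have length $n$, we have a finite sum
$$rs_w=\sum_vs_v\otimes c_v\qquad(c_v\in A).$$

The algebra $R$ acts faithfully on $\mathcal W\otimes A$, which is spanned by the images of these $s_w$. If $r\ne0$, we can therefore choose $w$ and $v$ with $c_v\ne0$.

Choose a number that occurs in none of the triples in this sum. Write $v\#$ for $v$ with that number appended to each component. Then $s_{v\#}^*s_{v'\#}=\delta_{v,v'}$ for the triples in the sum, so
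$$s_{v\#}^*\,r\,s_{w\#}=1\otimes c_v.$$
Since $A$ is simple, $\sum_ix_ic_vy_i=1$ for some $x_i,y_i\in A$. Let $s_i$ push the number $i$ onto the first stack. Then
$$\Big(\sum_is_i^*\otimes x_i\Big)(1\otimes c_v)\Big(\sum_is_i\otimes y_i\Big)=1.$$
This proves (R1), and hence simplicity. The construction commutes with extension of scalars, so $R$ is central simple. ∎

In Sections 7–9, $R$ is a finitely presented central simple $k$-algebra satisfying (R1) and (R2). By (R2), $R\cong R^2$ as right modules. Hence $R\cong M_n(R)$ as algebras for every $n\ge1$.

## 7. The unit group

In this section and the next, $k=\mathbb F_2$ and $U=R^\times$. Thus $U\cong\mathrm{GL}_n(R)$ for all $n$. We write $e_{ij}(r)=1+rE_{ij}$. For related work on linear groups over purely infinite rings, see [AGP] and [L].

**Theorem 7.1.** The group $U$ is finitely presented and simple, and has property (T).

### Idempotents

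For idempotents, write $e'\le e$ if $e'=ee'e$.

**Lemma 7.2.** Let $e,f\in R$ be nonzero idempotents.

1. $eR\cong R$, and hence $eRe\cong R$.
2. There are orthogonal nonzero idempotents $e'\le e$ and $f'\le f$.

*Proof.* By (R1), $R$ is a direct summand of $eR$, so $eR\cong eR\oplus R$. By (R2), $\phi(e)R\cong eR\oplus\phi(e)R$. Adding $(1-\phi(e))R$ gives $R\cong eR\oplus R$. This proves (1).

If $fe\ne0$, choose $x,y$ with $xfey=1$, and put
$$e'=eyaa^*xfe,\qquad f'=feybb^*xf.$$
These are nonzero idempotents below $e$ and $f$, and $f'e'=0$. Repeat with the roles exchanged to make the other product zero. Passing to smaller idempotents preserves the first equation. ∎

Let $\Delta$ be the following simplicial complex. Its vertices are the idempotents other than $0$ and $1$. Its simplices are the finite sets of pairwise orthogonal vertices whose sum is not $1$.

By Lemma 7.2(1), $U$ acts by conjugation transitively on the ordered simplices of each dimension. The link of a vertex $e$ is the corresponding complex for $(1-e)R(1-e)$, so it is isomorphic to $\Delta$. Also, every nonzero idempotent has a strictly smaller nonzero one.

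**Lemma 7.3.** The complex $\Delta$ is simply connected.

*Proof.* Given vertices $e,f$, choose orthogonal nonzero idempotents $g\le1-e$ and $h\le1-f$, and shrink both strictly. Then $e,g,h,f$ is a path. So $\Delta$ is connected, and so are all its vertex links.

Consider an edge loop $e_1,\dots,e_m$. If $0\ne e_i'\le e_i$, the link of $e_i$ lies in the link of $e_i'$. The two neighbours of $e_i$ in the loop can be joined within the link of $e_i$. Hence replacing $e_i$ by $e_i'$ does not change the free homotopy class of the loop.

Repeated use of Lemma 7.2(2) gives such $e_i'$ for all $i$, together with a nonzero idempotent $f$ orthogonal to all of them. After $f$ is shrunk strictly, the new loop lies in the link of $f$. It is therefore null-homotopic. ∎

For a vertex $e$, call
$$U(e)=\{u+1-e:u\in(eRe)^\times\}$$
a *corner*. All corners are conjugate, and they are isomorphic to $U$. The stabilizer of $e$ is $U(e)\times U(1-e)$. The stabilizer of an oriented edge is isomorphic to $U^3$.

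### Generation and property (T)

**Lemma 7.4.** $\mathrm{GL}_n(R)=E_n(R)$ for all $n\ge2$.

*Proof.* Identify $U$ with $\mathrm{GL}_2(R)$. The involution
$$w=e_{21}(a)\,e_{12}(a^*)\,e_{21}(a)=\begin{pmatrix}0&a^*\\a&1+aa^*\end{pmatrix}\tag{7.1}$$
exchanges the adjacent vertices $e=\mathrm{diag}(1,0)$ and $f=\mathrm{diag}(0,aa^*)$. The complex $\Delta$ is connected, and $U$ is transitive on its oriented edges. Hence $w$ and the diagonal matrices generate $\mathrm{GL}_2(R)$. Since $w\in U(e+f)$, the corners generate $U$.

By (R2), the automorphism $\mathrm{diag}(u,\phi(u))$ of $R^2$ is isomorphic to the automorphism $\phi(u)$ of $R$. The identity of $R$ is isomorphic to the identity of $R^2$. So $\mathrm{diag}(u,\phi(u),1)$ and $\mathrm{diag}(1,\phi(u),1)$ are conjugate in $\mathrm{GL}_3(R)$. Thus every element of a corner is a commutator in $U$, and $U$ is perfect.

By Whitehead's lemma, $E_2(R)$ contains $\mathrm{diag}([u,v],1)$ and $\mathrm{diag}(1,[u,v])$ for all $u,v\in U$. It therefore contains all invertible diagonal matrices, and equals $\mathrm{GL}_2(R)$.

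For larger $n$, identify the second summand of $R^2$ with $R^{n-1}$. The resulting isomorphism $\mathrm{GL}_2(R)\to\mathrm{GL}_n(R)$ maps $E_2(R)$ into $E_n(R)$. ∎

By (F3), $U\cong E_3(R)$ is finitely generated and has property (T).

### Simplicity

Let $N$ be a normal subgroup of $\mathrm{GL}_3(R)$ containing some $g\ne1$. The centre of $M_3(R)$ is $\mathbb F_2$, so $g$ fails to commute with some $e_{ij}(r)$. Write this matrix as $1+v\lambda$, where $v=\varepsilon_ir$, the vector $\varepsilon_i$ is a standard basis column, and $\lambda$ is the $j$th coordinate row. Put $r'=\lambda g^{-1}\varepsilon_i$.

There are an idempotent $e$ and left invertible elements $y_0,y_1$ with
$$er'y_0=0,\qquad(1-e)r'y_1=0.$$
This is trivial if $r'=0$. Otherwise choose $x,y$ with $xr'y=1$, and take $e=r'yaa^*x$, $y_0=yb$ and $y_1=ya$.

We have $1+v\lambda=(1+ve\lambda)(1+v(1-e)\lambda)$. One of the two factors, say $t$, fails to commute with $g$. For the corresponding column $w=\varepsilon_iy_0$ or $w=\varepsilon_iy_1$, both $t$ and $gtg^{-1}$ fix $w$. So $[g,t]$ is a nontrivial element of $N$ fixing $w$.

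The map $w\colon R\to R^3$ is split injective with nonzero cokernel. By Lemma 7.2(1), $w$ is the first column of an invertible matrix. After conjugating, we find a nontrivial element
$$h=\begin{pmatrix}1&\nu\\0&h'\end{pmatrix}\in N,\qquad h'\in\mathrm{GL}_2(R).$$

For a row $\mu=(\mu_2,\mu_3)$, put $u(\mu)=e_{12}(\mu_2)e_{13}(\mu_3)$. If $h'=1$, then $h=u(\nu)$. Otherwise $[h,u(\mu)]=u(\mu h'^{-1}-\mu)$ is nontrivial for some $\mu$. In either case $N$ contains a nontrivial $u(\mu)$.

Its commutator with $e_{23}(1)$ or with $e_{32}(1)$ is a nontrivial elementary matrix. By (R1) and the commutator relations, $N$ contains all elementary matrices. Lemma 7.4 gives $N=\mathrm{GL}_3(R)$.

### Finite presentation

Recall that $\mathrm{St}_n(R)$ has generators $x_{ij}(r)$, for $i\ne j$, which are additive in $r$. The other relations are
$$[x_{ij}(r),x_{jl}(r')]=x_{il}(rr')\quad(i\ne l),\qquad[x_{ij}(r),x_{lm}(r')]=1\quad(j\ne l,\ i\ne m).$$

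**Lemma 7.5.** The inclusion of a corner in $U$ factors through a finitely presented group.

*Proof.* Let $K$ be the kernel of the surjection $\mathrm{St}_4(R)\to\mathrm{GL}_4(R)$. Let $\beta\colon\mathrm{St}_4(R)\to\mathrm{St}_8(R)$ be stabilization. We show that $\beta(K)=1$. The corner inclusion $\mathrm{GL}_4(R)\to\mathrm{GL}_8(R)$ then factors through $\mathrm{St}_8(R)$, which is finitely presented by (F4).

*The subgroup $\beta(K)$ is central.* For $m>4$, the image of $\beta$ normalizes the column subgroup $\prod_{i\le4}x_{im}(R)$ and the row subgroup $\prod_{i\le4}x_{mi}(R)$. Each of these injects into $\mathrm{GL}_8(R)$, so $\beta(K)$ centralizes it. Together they generate $\mathrm{St}_8(R)$.

Any endomorphism $\theta$ of $R$, unital or not, induces an endomorphism $\theta_*$ of $\mathrm{St}_4(R)$ that preserves $K$. For $c^*c=1$, put $\theta^c(r)=crc^*$.

*The maps $\beta\theta^c_*$ and $\beta$ agree on $K$.* For $i\le4$, put $i'=i+4$ and
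$$w_i=x_{i'i}(c)\,x_{ii'}(c^*)\,x_{i'i}(c).$$
For $j\notin\{i,i'\}$, this element normalizes $x_{ij}(R)x_{i'j}(R)$ and $x_{ji}(R)x_{ji'}(R)$. These subgroups inject into $\mathrm{GL}_8(R)$. So the matrix calculation (7.1) shows that conjugation by $w_i$ sends
$$x_{ij}(r)\mapsto x_{i'j}(cr),\qquad x_{ji}(r)\mapsto x_{ji'}(rc^*).$$
It fixes the generators that involve neither $i$ nor $i'$.

Thus $w_1w_2w_3w_4$ conjugates $x_{ij}(r)$ to $x_{i'j'}(crc^*)$ for $i,j\le4$. Comparing with the case $c=c^*=1$ shows that $\beta\theta^c_*$ is conjugate to $\beta$. By centrality, the two maps agree on $K$.

*The swindle.* The images of $\theta^a_*$ and $\theta^b_*$ commute. For non-opposite pairs of indices this follows from the Steinberg relations and $a^*b=b^*a=0$. For opposite pairs, first write $x_{ij}(ara^*)=[x_{ih}(ara^*),x_{hj}(aa^*)]$ with a third index $h$.

By (R2), it follows that
$$\phi_*(x)=\theta^a_*(x)\,\theta^b_*(\phi_*x)\qquad(x\in\mathrm{St}_4(R)).$$
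For $x\in K$, applying $\beta$ gives $\beta(\phi_*x)=\beta(x)\,\beta(\phi_*x)$. Hence $\beta(x)=1$. ∎

Apply (F2) to $\Delta$. Since $U$ is finitely generated, so are the corners and the edge stabilizers. Hence $U$ has a presentation on finitely many generators whose relations are those of $U(e)$, those of $U(1-e)$, and finitely many others.

For each of these two corners, factor its inclusion through a finitely presented group $P$. Add the generators and relations of $P$ to the presentation. Add relations identifying each generator of $P$ with its image in $U$, and each generator of the corner with its image in $P$. These finitely many relations hold in $U$, and they imply all the relations of the corner. So $U$ is finitely presented. This proves Theorem 7.1. ∎

## 8. The multiplicative monoid

**Theorem 8.1.** For $k=\mathbb F_2$, the monoid $(R,\cdot)$ is congruence-free and finitely presented.

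*Proof.* **Congruences.** Suppose a congruence identifies distinct elements $x$ and $y$. It suffices to show that it identifies $0$ and $1$. Applying (R1) to $x-y$, we may assume that $x=y+1$. If $y\in\mathbb F_2$, we are done.

Otherwise $y$ is not central. The ring $R\cong M_2(R)$ is generated by idempotents, so $ey(1-e)\ne0$ for some idempotent $e$. Choose $u\in Re$ and $v\in(1-e)R$ with $uyv=1$, and note that $uv=0$. Put $v'=yv-vuy^2v$. Then $uv'=1$ and $uyv'=0$. So the congruence identifies $uxv'=1$ with $uyv'=0$.

**A presentation.** Every $r\in R$ equals $a^*ua$ for a unit $u$. Indeed, take $u=ara^*+ab^*+ba^*$, which corresponds to the invertible matrix $\left(\begin{smallmatrix}r&1\\1&0\end{smallmatrix}\right)$. By this and Lemma 7.2(1), there are units $u_1,u_2,u_3$ with
$$aa=u_1a,\qquad a^*a^*=a^*u_2,\qquad aa^*=a^*u_3a.\tag{8.1}$$
For $u\in U$, put $u^+=aua^*+bb^*$. This defines an endomorphism of $U$.

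Let $\mathcal M$ be the monoid generated by the group $U$ and symbols $a,a^*$, subject to (8.1) and the following relations:

- $a^*a=1$;
- $au=u^+a$ and $ua^*=a^*u^+$, for $u\in U$;
- each equation $ha=a$ or $a^*h=a^*$, with $h\in U$, that holds in $R$.

Identify $aR$ with $R$ and $bR$ with $R^2$. The group $\{h:ha=a\}$ becomes the group of matrices $\left(\begin{smallmatrix}1&\nu\\0&h'\end{smallmatrix}\right)$ in $\mathrm{GL}_3(R)$. It is generated by $\mathrm{GL}_2(R)$ and $e_{12}(1)$, so it is finitely generated. The same holds for $\{h:a^*h=a^*\}$. Thus finitely many of the relations suffice, and $\mathcal M$ is finitely presented by Theorem 7.1.

The natural map $\mathcal M\to R$ is onto. We show that it is injective.

The relations show that the subset $a^*Ua$ of $\mathcal M$ contains $U$, $a$ and $a^*$. It is closed under products, because
$$(a^*ua)(a^*u'a)=a^*\,u_2u^+u_3u'^+u_1\,a.$$
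Hence $\mathcal M=a^*Ua$. The subsets $a^*U$ and $Ua$ are also closed under products. By the last family of relations, each of them injects into $R$.

For elements $\lambda\in a^*U$ and $v\in Ua$ of $R$, let $[\lambda,v]\in\mathcal M$ be the product of their lifts to these subsets. It remains to show that $[\lambda,v]$ depends only on $r=\lambda v$. We have
$$[\lambda g,v]=[\lambda,gv]\quad(g\in U),\qquad[\lambda,v]=[\lambda a^*,av].$$
View $(\lambda,v)$ as a diagram $R\xrightarrow{v}P\xrightarrow{\lambda}R$ with $P\cong R$. The first rule says that $[\lambda,v]$ is unchanged by isomorphisms of $P$. The second says that it is unchanged by adding a summand $R$ to $P$ and extending both maps by zero.

So we may pass to $P=R^3$, with row $(\lambda,0,0)$ and column $(v,0,0)$. Choose $\rho,\mu$ with $\lambda\rho=\mu v=1$. The automorphism
$$(m,x,y)\mapsto(m-\rho x,\ x,\ y+\mu m)$$
carries this pair to the row $(\lambda,1,0)$ and column $(v,0,1)$. The automorphism
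$$(m,x,y)\mapsto(m-vy,\ x+\lambda m,\ y)$$
carries that pair to the row $(0,1,0)$ and column $(0,r,1)$. The last pair depends only on $r$. ∎

## 9. The Lie algebra

Now $k$ is again any finitely generated field.

**Theorem 9.1.** The Lie algebra $R/k$ is finitely presented and central simple.

*Proof.* If $c^*c=1$, then $r-crc^*=[c^*,cr]$. So (R2) gives $\phi(r)\equiv r+\phi(r)$ modulo $[R,R]$, and hence $R=[R,R]$. Since $\mathfrak{sl}_5(R)$ consists of the matrices with trace in $[R,R]$, we have
$$R\cong\mathfrak{gl}_5(R)=\mathfrak{sl}_5(R).$$
This Lie algebra is generated by the elements $rE_{ij}$ with $i\ne j$.

**Simplicity.** Suppose an ideal of $\mathfrak{gl}_5(R)$ contains some $m\notin k$. If $m$ is diagonal, some $[m,rE_{ij}]$ is nonzero and off-diagonal. So we may assume $m_{12}\ne0$. The ideal then contains
$$[[E_{31},[m,E_{24}]],E_{45}]=m_{12}E_{35}.$$
As $R$ is simple, further brackets give every $rE_{ij}$ with $i\ne j$. So $R/k$ is simple. This argument applies after any extension of scalars.

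**Vanishing of $HC_1(R)$.** Let $\langle R,R\rangle$ be the quotient of $R\otimes R$ by the relations
$$\langle x,y\rangle=-\langle y,x\rangle,\qquad\langle x,yz\rangle=\langle xy,z\rangle+\langle zx,y\rangle.$$
The group $HC_1(R)$ is the kernel of $\langle x,y\rangle\mapsto[x,y]$.

The second relation gives $\langle z,1\rangle=0$. For $c^*c=1$, it therefore gives $\langle zc^*,c\rangle=-\langle cz,c^*\rangle$, and then
$$\langle cxc^*,cyc^*\rangle=\langle cx,yc^*\rangle+\langle yxc^*,c\rangle=\langle x,y\rangle+\langle c[x,y],c^*\rangle.$$
So $r\mapsto crc^*$ induces the identity on $HC_1(R)$. The same relation gives $\langle axa^*,byb^*\rangle=0$.

By (R2), we get $\phi_*\omega=\omega+\phi_*\omega$ for every $\omega\in HC_1(R)$. Hence $HC_1(R)=0$, and (F5) gives $R\cong\mathfrak{st}_5(R)$.

**Finite presentation.** It remains to show that $\mathfrak{st}_5(R)$ is finitely presented. This is known from work of Zelmanov and Zhang [ZZ]; we include the short argument. The generators $x_{ij}(r)$ are $k$-linear in $r$, and the relations are
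$$[x_{ij}(u),x_{jl}(v)]=x_{il}(uv)\quad(i\ne l),\qquad[x_{ij}(u),x_{lm}(v)]=0\quad(j\ne l,\ i\ne m).$$

First consider a free algebra of finite rank in place of $R$. Keep only the generators indexed by words of length at most $2$, and the relations with $|u|+|v|\le2$. We recover the others by induction on the total length $n\ge3$.

Take a relation of the second kind with $u,v$ nonempty and $|u|+|v|=n$. By symmetry we may assume $|u|\ge2$. Write $x_{ij}(u)=[x_{ih}(u'),x_{hj}(u'')]$, with $u',u''$ nonempty and $h\notin\{i,j,l,m\}$. Both factors commute with $x_{lm}(v)$ by induction, so the relation holds.

Next let $w=uvv'$ have length $n$, with $u,v'$ nonempty, and let $i,j,h,l$ be distinct. We now know that $x_{ij}(u)$ commutes with $x_{hl}(v')$. The Jacobi identity gives
$$[x_{ij}(u),x_{jl}(vv')]=[x_{ih}(uv),x_{hl}(v')].$$
So this bracket depends neither on the middle index nor on the factorization of $w$ into two nonempty words. Define $x_{il}(w)$ to be this bracket.

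In the remaining relations, one word is empty and the other has length $n$. They follow by expanding the long term as a bracket through a fresh index and applying the Jacobi identity. This completes the induction.

For $R$ itself, add the relations $x_{ij}(r)=0$ for all $i\ne j$ and the finitely many defining relators $r$ of $R$. These suffice, because the set of $r$ for which all $x_{ij}(r)$ vanish is a two-sided ideal. One further relation kills $k$. ∎

## 10. Proofs of Theorems A and B

**Theorem B.** Embed the given algebra in a finitely presented central simple algebra $A''$ by Proposition 5.3. Put $R=C\otimes A''$. This algebra is finitely presented. By Proposition 6.1, it is central simple and satisfies (R1) and (R2). Theorems 7.1, 8.1 and 9.1 apply. ∎

**The embeddings in Theorem A.** Part 3 is Proposition 5.3.

For a group or semigroup with solvable word problem, apply Theorem B to its algebra over $\mathbb F_2$, after adjoining an identity if necessary. The group embeds in $R^\times$, and the semigroup embeds in $(R,\cdot)$.

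Let $\mathfrak g$ be a finitely generated Lie algebra with decidable linear dependence. It has a basis with computable coordinates. By the Poincaré–Birkhoff–Witt theorem, its enveloping algebra also has decidable linear dependence. Apply Theorem B to that algebra. Since $\mathfrak g\cap k=0$, the Lie algebra $\mathfrak g$ embeds in $R/k$.

**The quasi-isometric embedding.** By (F6), we may assume that the given group $G$ is finitely presented. Let $\Gamma$ act on $\Xi$ as in Theorem C, with $K=1$. Since $G$ is a retract of $\Gamma$, it is undistorted in $\Gamma$. Over $\mathbb F_2$, put
$$R=C\otimes\big(C^{\otimes\Xi}\rtimes\Gamma\big),$$
where $\Gamma$ permutes the factors.

The algebra $C$ is infinite-dimensional, and it is central simple by Proposition 6.1 with $A=k$. So the second tensor factor is finitely presented and central simple, by Lemmas 2.1 and 5.2. By Proposition 6.1 and Theorem 7.1, $R^\times$ is a finitely presented simple Kazhdan group containing $\Gamma$.

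The ring $R$ is graded by $\Gamma$. For $r\ne0$, let $\|r\|$ be the largest word length of an element of $\Gamma$ in the support of $r$. Then $\|uv\|\le\|u\|+\|v\|$ for units $u,v$. If $c$ bounds $\|\cdot\|$ on a finite symmetric generating set of $R^\times$, then
$$|g|_\Gamma=\|g\|\le c\,|g|_{R^\times}\qquad(g\in\Gamma).$$
Hence $\Gamma$, and therefore $G$, is undistorted in $R^\times$.

**The converses.** These follow from Kuznetsov's argument. In a finitely presented structure, equality of words is recursively enumerable. In a nontrivial finitely presented simple group or congruence-free monoid, $u\ne v$ holds exactly when the extra relation $u=v$ makes every generator trivial. This condition is also recursively enumerable, so the word problem is solvable.

In a finitely presented central simple associative or Lie algebra, linear dependence is recursively enumerable. Fix a nonzero element $r_0$. By Jacobson's density theorem, $r_1,\dots,r_n$ are linearly independent exactly when there are operators $\mu_i$ in the multiplication algebra with $\mu_i(r_j)=\delta_{ij}r_0$. So independence is recursively enumerable too, and linear dependence is decidable.

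Each of these decidability properties passes to finitely generated substructures. ∎
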